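\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand\CC{{\mathbb C}}\newcommand\PP{{\mathbb P}}
\newcommand\ZZ{{\mathbb Z}}\newcommand\QQ{{\mathbb Q}}
\newcommand\FF{{\mathbb F}}
\newcommand\cO{{\mathcal O}}\newcommand\cS{{\mathcal S}}
\newcommand\cE{{\mathcal E}}\newcommand\cA{{\mathcal A}}
\newcommand\cI{{\mathcal I}}
\newcommand\pd{\operatorname{pd}}\newcommand\wt{\operatorname{wt}}
\newcommand\ord{\operatorname{ord}}\newcommand\Hom{\operatorname{Hom}}
\newtheorem{theo}{Theorem}\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}\newtheorem{coro}{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\square$\bigskip}

\begin{document}
\title{The multiplicative eigenvalue problem in every Lie type:\\
polynomial time algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a compact, simple and simply connected Lie group. The tuples of
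conjugacy classes of $K$ whose product contains the identity form a polytope.
Its facets are governed by the quantum Belkale-Kumar product, and they are too
numerous to be checked one by one.

We prove that membership in this polytope can be decided without error in
expected polynomial time, the group being part of the input and the classes
being written in binary. If the answer is negative, the algorithm finds a
violated inequality. We also give a deterministic algorithm, which is
polynomial in the rank, the number of classes and their common denominator.

The first algorithm rests on an estimate for elementary modifications of vector
bundles on $\PP^1$. The second is a local search on a product of flag varieties.
\end{abstract}

\section{Introduction}

Let $K$ be a compact, simple and simply connected Lie group with
complexification $G$. Choose a maximal torus and a Borel subgroup $T\subset B$
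of $G$, and let $\theta$ be the highest root.

\bigskip\noindent{\bf The multiplicative eigenvalue problem.}
The conjugacy classes of $K$ are indexed by the alcove
$$
\cA=\{\tau\;:\;\alpha(\tau)\geq0\mbox{ for all roots }\alpha>0,\quad
\theta(\tau)\leq1\},
$$
the class $C(\tau)$ being that of $\exp(2i\pi\tau)$. For $s\geq3$ set
$$
\Delta_s(K)=\{(\tau_1,\dots,\tau_s)\in\cA^s\;:\;1\in C(\tau_1)\cdots C(\tau_s)\}.
$$
This is a convex polytope \cite{MW}. Agnihotri-Woodward \cite{AW} and Belkale
\cite{Be} for ${\rm SU}(n)$, and Teleman-Woodward \cite{TW} in general,
described it by inequalities
\begin{equation}\label{eq:TW}
\sum_{j=1}^s\langle u_j\omega_P,\tau_j\rangle\leq d .
\end{equation}
Here $P$ is a maximal parabolic subgroup with fundamental weight $\omega_P$, and
$(u_1,\dots,u_s;d)$ indexes a nonzero Gromov-Witten invariant of $G/P$. The
minimal list is selected by a quantum version of the Belkale-Kumar product
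\cite{BK2,Re13}.

\bigskip\noindent{\bf Motivations.}
The Belkale-Kumar product \cite{BK}, which Ressayre constructs from
distributions on $G/P$ in \cite{Re17}, was introduced to make eigenvalue
problems tractable by discarding redundant inequalities. Yet the minimal list
remains exponentially long: for ${\rm SU}(2)$ there are $2^{s-1}$ inequalities
\eqref{eq:TW}. A rule for the structure constants, as sought in \cite{Re17},
examines one inequality at a time. So do the type A rules of Lam \cite{Lam} and
Hodges-Yin \cite{HY}, and the vanishing test of Pak-Robichaux \cite{PR}, which
moreover concern ordinary cohomology. Our aim is to handle the whole system at
once, in every type.

\bigskip\noindent{\bf The results.}
The input consists of the Cartan type of $K$ and of rational points
$\tau_1,\dots,\tau_s\in\cA$. Each $\tau_j$ is given by the values of the simple
roots on it, written in binary. Neither the rank nor $s$ is fixed.

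\begin{theo}\label{th:zpp}
There is a randomized algorithm which decides whether
$(\tau_1,\dots,\tau_s)\in\Delta_s(K)$, is never wrong, and runs in expected
polynomial time. If the answer is negative, it returns a linear inequality
which holds on $\Delta_s(K)$ and fails at $(\tau_1,\dots,\tau_s)$.
\end{theo}

\begin{theo}\label{th:det}
There is a deterministic algorithm for the same decision problem, whose running
time is polynomial in the rank of $K$, in $s$ and in the common denominator of
the input.
\end{theo}

Only those inequalities \eqref{eq:TW} with polynomially bounded $d$ can fail on
$\cA^s$. Hence the equivalence of separation and optimization
\cite[Chapter~6]{GLS} applies.

\begin{coro}
A rational linear form can be maximized exactly over $\Delta_s(K)$, or over its
intersection with a given rational polyhedron, without error and in expected
polynomial time.
\end{coro}

\noindent{\bf Known cases.}
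For sums of adjoint orbits, the polytopes of Knutson-Tao \cite{KT} and
Berenstein-Zelevinsky \cite{BZ} turn the question into a linear program; see
\cite{DM,MNS}. For a fixed group the multiplicative problem is a linear program
too (Section~\ref{sec:exc}), so the content of our theorems lies in the
classical series. We know of no published polynomial time algorithm for these.
The published algorithms for the semistability of a given configuration of
subspaces \cite{GGOW,IOS} rely on operator scaling or on the noncommutative
rank \cite{IQS}. Their running time is polynomial in the weights, and thus
exponential in our input size.

\bigskip\noindent{\bf The proofs.}
In Section~\ref{sec:par} the problem is reduced to maximizing a function
$\sum_iw_i\dim(Z\cap F_i)-\mu\dim Z$ over the subspaces $Z$ of a vector space.
This follows the passage from sheaves to Kronecker modules in \cite{AK}.

The weights $w_i$ are exponentially large. We convert them, one binary digit at
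a time, into the degrees of a vector bundle on $\PP^1$, by alternating double
covers and elementary modifications. Turning filtrations into bundles on a
highly ramified cover is an idea of Faltings-W\"ustholz \cite{FW}. The
difficulty is that each double cover doubles the errors made before it. We show
in Section~\ref{sec:mod} that a modification at a generic point makes an
exponentially small error. The argument differentiates a destabilizing
subbundle, as in the Grauert-M\"ulich theorem, and iterates the construction.
Theorem~\ref{th:zpp} follows in Sections~\ref{sec:scal} and \ref{sec:zpp}.

For Theorem~\ref{th:det}, general flags have to be found without random
choices. We prove in Section~\ref{sec:det} that the instability has no false
local minimum when a single coordinate is changed at a time. Geelen \cite{Ge}
used a search of this kind for matrix completion.

\bigskip\noindent{\bf What is not proved.}
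We do not obtain a deterministic algorithm which is polynomial for binary
input. We also do not give the positive rule, uniform in the type, that
motivates \cite{Re17}.

\section{Parabolic degree}\label{sec:par}

\subsection{The Teleman-Woodward criterion}

Mark the points $x_j=j$ of $\PP^1$, for $1\leq j\leq s$. Let $y=(y_{j,\alpha})$
be a family of scalars indexed by $j$ and by the positive roots. Set
$g_j=\prod_{\alpha>0}U_{-\alpha}(y_{j,\alpha})$, where $U_\alpha$ denotes a root
subgroup and the order is fixed. These are coordinates on an open subset of
$(G/B)^s$.

The \emph{type} of a morphism $\sigma:\PP^1\to G/P$ consists of $P$, of the
degree $d$ of $\sigma$, and of the cells $Bu_jP/P$ containing the points
$g_j^{-1}\sigma(x_j)$. A type is \emph{general} if it occurs for a dense set of
$y$. We call $y\in\CC^{s\dim G/B}$ \emph{generic} if its coordinates are
algebraically independent over $\QQ$. A given type occurs on a constructible
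set defined over $\QQ$. Hence the general types are those which occur at a
generic $y$.

\begin{theo}[\cite{TW}]\label{th:TW}
A point of $\cA^s$ lies in $\Delta_s(K)$ if and only if \eqref{eq:TW} holds for
every general type with $P$ maximal.
\end{theo}

In \cite[\S3--4]{TW} this appears as the semistability of the trivial bundle
with general flags, for $\theta(\tau_j)<1$. It extends to $\cA^s$ because both
conditions define closed convex sets containing $0$.

\subsection{The exceptional groups}\label{sec:exc}

Write $C(\tau^*)=C(\tau)^{-1}$; the map $\tau\mapsto\tau^*$ is linear. A point
of $\cA^s$ lies in $\Delta_s(K)$ if and only if there are
$\xi_1,\dots,\xi_{s-1}\in\cA$ such that
$$
\xi_1=\tau_1,\qquad \xi_{s-1}=\tau_s^*,\qquad
(\xi_{j-1},\tau_j,\xi_j^*)\in\Delta_3(K)\quad(1<j<s).
$$
For fixed $K$ this is a linear program of polynomial size, and duality provides
a separating inequality. This proves both theorems for the five exceptional
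groups, and for the classical groups of small rank.

\subsection{The classical groups}

From now on $G$ is ${\rm SL}_N$, ${\rm Sp}_N$ or ${\rm Spin}_N$, with $N\geq7$.
It acts on $k^N$, with weight basis $\varepsilon_1,\dots,\varepsilon_N$. In this
section $k$ is algebraically closed of characteristic $0$. For ${\rm SL}_N$,
every subspace is called isotropic.

Let $\tau_{jl}$ be the eigenvalue of $\tau_j$ on $\varepsilon_l$. Then
$|\tau_{jl}|\leq1$ and $\sum_l\tau_{jl}=0$. Let $D$ be a common denominator of
the $\tau_{jl}$; it may be taken to be $2N$ times that of the input.

Let $X$ be a connected component of a Grassmannian of isotropic subspaces. Its
$B$-orbits are those of coordinate subspaces $k^I$. For $q\in B\cdot k^I$ set
$\wt_j(q)=\sum_{l\in I}\tau_{jl}$. A morphism $\sigma:\PP^1\to X$ is an isotropic
subbundle $\cS$ of $\cO^N$, and its type gives the inequality
\begin{equation}\label{eq:iso}
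\deg\cS+\sum_j\wt_j\big(g_j^{-1}\sigma(x_j)\big)\leq0 .
\end{equation}
For $P$ maximal, $G/P$ is such an $X$, and \eqref{eq:iso} is \eqref{eq:TW}
multiplied by $1$ or $2$. The only other proper $X$ parametrizes the
$(N/2-1)$-planes in the even orthogonal case. There, \eqref{eq:iso} is the sum
of the inequalities \eqref{eq:TW} for the two maximal isotropic subbundles
containing $\cS$. So Theorem~\ref{th:TW} remains true with the inequalities
\eqref{eq:iso}.

\medskip
If $E$ is a vector bundle on $\PP^1$ and $S$ is a subspace of its generic fibre,
$\deg_ES$ denotes the degree of the subbundle defined by $S$. This function is
\emph{supermodular}:
$$
\deg_E(S+S')+\deg_E(S\cap S')\geq\deg_ES+\deg_ES'.
$$
For $0\leq b\leq1$, let $E^b$ be the bundle with generic fibre $k(t)^N$ whose
local sections $v$ are regular outside the marked points and satisfy
$$
\ord_{x_j}(g_j^{-1}v)_l\geq-\lfloor\tau_{jl}+b\rfloor\qquad\mbox{for all }j,l.
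$$
The \emph{parabolic degree} of a subspace $S\subset k(t)^N$ is
$\pd(S)=\int_0^1\deg_{E^b}S\,db$. It is supermodular, with values in
$\frac1D\ZZ$.

\begin{lemma}\label{lem:pd}
\begin{enumerate}
\item If $S$ is isotropic, $\pd(S)$ is the left side of \eqref{eq:iso}.
\item For ${\rm Sp}_N$ and ${\rm Spin}_N$, one has $\pd(S^\perp)=\pd(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat\cO$ be the completed local ring at $x_j$. Then
$g_j^{-1}\cS=\gamma\cdot\hat\cO^I$ for some $\gamma\in G(\hat\cO)$ with
$\gamma(x_j)\in B$, where $I$ is the position of $g_j^{-1}\sigma(x_j)$. Such a
$\gamma$ is a product of an element of $T(\hat\cO)$ and of elements
$U_\alpha(c)$, with $\ord c\geq0$ if $\alpha>0$ and $\ord c\geq1$ if $\alpha<0$.
Since $\tau_j\in\cA$, we have $\ord c+\alpha(\tau_j)\geq0$ in both cases. Hence
$\gamma$ preserves the lattice $\{v:\ord v_l+\tau_{jl}\geq-b\mbox{ for all }l\}$.
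The point $x_j$ therefore contributes $\sum_{l\in I}\lfloor\tau_{jl}+b\rfloor$
to $\deg_{E^b}S-\deg\cS$. The first assertion follows from
$\int_0^1\lfloor\tau+b\rfloor\,db=\tau$.

For almost every $b$, the bilinear form identifies $E^{1-b}$ with the dual of
$E^b$. Thus $\deg_{E^{1-b}}S^\perp=\deg_{E^b}S-\deg E^b$. We integrate and use
$\sum_l\tau_{jl}=0$.
\end{proof}

Set $\eta=1/(D(N+1))$, and define the \emph{instability} of $y$ by
$$
\Phi(y)=\max_S\big(\pd(S)-\eta\dim S\big)\geq0 .
$$

\begin{prop}\label{prop:phi}
The maximum is attained at a unique subspace $S(y)$, which is isotropic. One
has $\Phi(y)\leq sN$. For generic $y$, the point $(\tau_j)$ lies in
$\Delta_s(K)$ if and only if $\Phi(y)=0$.
\end{prop}

\begin{proof}
By supermodularity, the subspaces maximizing $\pd$ are closed under
intersection. Since $\eta N<1/D$, the smallest of them is the unique maximizer
$S(y)$. By Lemma~\ref{lem:pd}, $S(y)^\perp$ maximizes $\pd$ too, so it contains
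$S(y)$. The other assertions follow from Lemma~\ref{lem:pd} and
Theorem~\ref{th:TW}.
\end{proof}

\subsection{Reduction to a configuration of subspaces}

Set $e=2sN$. Let $H$ be the space of $v\in k(t)^N$ having poles of order at most
$2$ at the $x_j$, of order at most $e$ at $\infty$, and no other pole. It
contains $H^b={\rm H}^0(E^b(e\infty))$. For a $k$-subspace $A\subset H$ set
$$
\nu(A)=\dim A-\dim(A\cap tA),\qquad
\gamma(A)=\int_0^1\dim(A\cap H^b)\,db-(e+1+\eta)\,\nu(A).
$$

\begin{lemma}\label{lem:gamma}
The maximum of $\gamma$ is $\Phi(y)$. If it is positive, every maximizer spans
$S(y)$ over $k(t)$.
\end{lemma}

\begin{proof}
Let $A\neq0$ span $S$, and let $A'=\{a\in A:ta\in A\}$. The map
$A'\otimes_kk(t)\to A\otimes_kk(t)$ which sends $a$ to
$a\otimes t-(ta)\otimes1$ is injective. Its image lies in the kernel of the
projection onto $S$. Hence $\nu(A)\geq\dim S$, and
\begin{equation}\label{eq:gam}
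\gamma(A)\leq\int_0^1\dim(S\cap H^b)\,db-(e+1+\eta)\dim S.
\end{equation}

Let $\cS^b\subset E^b$ be the subbundle defined by $S$. Then
$\cS^0\subset\cS^b\subset\cS^1=\cS^0(\sum x_j)$, and the line bundle summands of
$\cS^1$ have degree at most $2s$.

Suppose that $\cS^0$ has a summand of degree less than $-e$. Then $\cS^1$ has
one of degree at most $s-e-1$. So $\pd(S)\leq\deg\cS^1<0$, and
$$
\dim(S\cap H^b)\leq(\dim S-1)(e+1+2s)+s<(e+1)\dim S.
$$
Thus $\gamma(A)<0$ in this case.

Otherwise, every bundle containing $\cS^0$ with generic fibre $S$ has all its
summands of degree at least $-e$. By Riemann-Roch, the right side of
\eqref{eq:gam} equals $\pd(S)-\eta\dim S$. Moreover $\nu(S\cap H)=\dim S$, so
this value is attained by $A=S\cap H$.
\end{proof}

\begin{prop}\label{prop:lin}
Let $W=H\oplus H$ and $n=\dim W$. One can write down in polynomial time
subspaces $F_1,\dots,F_m$ of $W$ and positive integers $w_1,\dots,w_m,\mu$ with
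the following properties.
\begin{enumerate}
\item The function $f_0(Z)=\sum_iw_i\dim(Z\cap F_i)-\mu\dim Z$ on the subspaces
of $W$ has maximum $2\Phi(y)/\eta$. If this is positive, every maximizer is of
the form $A\oplus A$, where $A$ spans $S(y)$.
\item The numbers $n$ and $m$ are polynomial in $s$ and $N$. The $w_i$ and $\mu$
are polynomial in $s,N,D$ and independent of $y$. Also $\sum_iw_i>\mu$.
\item Each $F_i$ is the kernel of a matrix $\pi_i$ with entries in
$\ZZ[\frac12][y]$, of degree at most $2$ in each variable.
\end{enumerate}
\end{prop}

\begin{proof}
The function $b\mapsto H^b$ is constant on at most $sN+1$ intervals, whose
lengths lie in $\frac1D\ZZ$. Take the following subspaces of $W$:
\begin{itemize}
\item the $H^b\oplus0$, weighted by these lengths;
\item $\{(a,a'):a'=ta\}$, with weight $e+1+\eta$;
\item the two factors and the diagonal, denoted $W_1,W_2,W_3$, each with weight
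$M_0=4(e+3)n$.
\end{itemize}
Take $\mu=(e+1+\eta+3M_0)/2$. Then $f_0(A\oplus A)=\gamma(A)$.

The $W_i$ meet pairwise in $0$, so $\sum_i\dim(Z\cap W_i)\leq\frac32\dim Z$.
Equality holds only if $Z$ is of the form $A\oplus A$. For any other $Z$ we get
$f_0(Z)\leq(e+3)n-M_0/2<0$. It remains to multiply the weights and $\mu$ by
$2/\eta$, and to apply Lemma~\ref{lem:gamma}.

For the last assertion, identify $H$ with a space of polynomial vectors through
multiplication by $\prod_j(t-j)^2$. Then $H^b$ is defined by the vanishing of
some Taylor coefficients of the $g_j^{-1}v$.
\end{proof}

The function $\dim(Z\cap\ker\pi_i)$ is upper semicontinuous, and Grassmannians
are proper. Hence
\begin{equation}\label{eq:usc}
\max f_0\mbox{ is upper semicontinuous on }{\rm Spec}\,\ZZ[\textstyle\frac12][y],
\end{equation}
the maximum being taken in the geometric fibres.

\section{Elementary modifications}\label{sec:mod}

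\subsection{Weighted bundles}

A \emph{weighted bundle} $\cE$ consists of a vector bundle $E$ of rank $n\geq2$
on $\PP^1_\CC$, of subspaces $F_1,\dots,F_m$ of its generic fibre $\mathbf E$,
and of rational numbers $r_1,\dots,r_m\geq0$. For a subspace
$S\subset\mathbf E$ and a real number $\lambda$, set
$$
f(S)=\deg_ES+\sum_ir_i\dim(S\cap F_i),\qquad
\phi_\cE(\lambda)=\max_S\big(f(S)-\lambda\dim S\big).
$$
The function $f$ is supermodular. We use two operations.

The \emph{double} $2\cE$ is obtained by pulling back $E$ and the $F_i$ by
$t\mapsto t^2$, and by doubling the $r_i$. The largest maximizer for $2\cE$ is
unique. It is therefore stable under $t\mapsto-t$, and it is a pullback. Hence
\begin{equation}\label{eq:double}
\phi_{2\cE}(2\lambda)=2\phi_\cE(\lambda).
\end{equation}

Now fix $z\in\CC$ and an index $i$, and write $F=F_i$, $r=r_i$ and $u=t-z$. Let
$\Lambda$ be the stalk of $E$ at $z$. For an integer $a\geq0$ set
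$$
\Lambda_a=\Lambda+u^{-a}(\Lambda\cap F).
$$
If $r\geq1$, the \emph{modification} $\cE'$ of $\cE$ along $F$ at $z$ is obtained
by replacing $\Lambda$ by $\Lambda_1$ and $r$ by $r-1$.

\begin{theo}\label{th:mod}
Assume that $\cE$ is defined over a subfield $k_0$ of $\CC$, and that $z$ is
transcendental over $k_0$. Let $\ell\geq1$ be an integer such that
$r\geq1+n\ell$. Then, for every $\lambda$,
$$
\phi_\cE(\lambda)\leq\phi_{\cE'}(\lambda)\leq\phi_\cE(\lambda)
+n^2(1+n\ell)\exp(-4\ell/n^2).
$$
\end{theo}

The rest of this section is devoted to the proof.

\subsection{Contact orders}

A bar denotes the image in $\mathbf E/F$. Let $S\subset\mathbf E$. By the theory
of elementary divisors, $S\cap\Lambda$ has a basis consisting of a basis of
$S\cap F\cap\Lambda$ and of vectors $v_h$ with $\bar v_h=u^{\kappa_h}\bar e_h$,
where the $\bar e_h$ form a basis of $\bar S\cap\bar\Lambda$. We call the
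integers $\kappa_h\geq0$ the \emph{contact orders} of $S$. Set
$$
J_a(S)=\sum_h\min(\kappa_h,a),\qquad J_\infty(S)=\sum_h\kappa_h .
$$
The lattice $S\cap\Lambda_a$ is spanned by $u^{-a}(S\cap F\cap\Lambda)$ and the
vectors $u^{-\min(\kappa_h,a)}v_h$. Therefore
\begin{equation}\label{eq:length}
{\rm length}\big((S\cap\Lambda_a)/(S\cap\Lambda)\big)=a\dim(S\cap F)+J_a(S).
\end{equation}
In particular, the function $f'$ attached to $\cE'$ is
\begin{equation}\label{eq:fprime}
f'=f+J_1\geq f .
\end{equation}
This identity holds over any field and for any $z$. It gives the first
inequality of Theorem~\ref{th:mod}.

\subsection{A Wronskian inequality}

Choose a derivation $\partial$ of $\CC$ which vanishes on $k_0$ and satisfies
$\partial z=1$. Extend it to $\CC(t)$ by $\partial t=0$, and to $\mathbf E$ by
means of the $k_0$-structure. It preserves every stalk of $E$ and every $F_j$.

A $\partial$-stable subspace $S$ is defined over the field of constants of
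$\partial$. The finitely many points at which it has a nonzero contact order
with $F$ are algebraic over that field, so they are killed by $\partial$. Thus
\begin{equation}\label{eq:const}
J_\infty(S)=0\quad\mbox{if }\partial S\subset S .
\end{equation}
For any other $S$, set
$$
S^+=S+\partial S,\qquad S^-=\{v\in S:\partial v\in S\}.
$$
Then $\partial$ induces a $\CC(t)$-linear isomorphism $\beta:S/S^-\to S^+/S$.
Let $c\geq1$ be the dimension of these two spaces. For a function $\chi$ on
subspaces, write
$$
\nabla\chi=\chi(S^+)+\chi(S^-)-2\chi(S).
$$

\begin{lemma}\label{lem:wron}
Let $\delta=\nabla\dim(\,\cdot\,\cap F)$. Then $\delta\geq0$, and there is an
integer $o$ such that
\begin{enumerate}
\item $\nabla f\geq o+r\delta$;
\item $o+a\delta+\nabla J_a\geq-n$ for every $a\geq0$;
\item $o+\nabla J_\infty\geq0$ if $\delta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $j$, the map $\beta$ sends $(S\cap F_j)/(S^-\cap F_j)$ injectively into
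$(S^+\cap F_j)/(S\cap F_j)$. So $\nabla\dim(\,\cdot\,\cap F_j)\geq0$.

The lattice $\Lambda_a$ induces lattices in $S/S^-$ and in $S^+/S$. Let $o_a$ be
the order of $\det\beta$ with respect to them, and set $o=o_0$. Since $\partial$
preserves all stalks of $E$, $\det\beta$ is a nonzero regular section of a line
bundle of degree $\nabla\deg_E$. Hence $\nabla\deg_E\geq o$, which gives the
first assertion.

By \eqref{eq:length}, $o_a=o+a\delta+\nabla J_a$. The operator $u\partial$
preserves $\Lambda_a$, so $o_a\geq-c\geq-n$. This is the second assertion.

Assume that $\delta=0$. Then $\beta$ induces isomorphisms
$$
\beta':\frac{S\cap F}{S^-\cap F}\longrightarrow\frac{S^+\cap F}{S\cap F},
\qquad
\beta'':\bar S/\overline{S^-}\longrightarrow\overline{S^+}/\bar S .
$$
Take $a$ larger than all contact orders of $S$, $S^+$ and $S^-$. For each of
these three subspaces $Y$ there is an exact sequence
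$$
0\to u^{-a}(Y\cap F\cap\Lambda)\to Y\cap\Lambda_a\to\bar Y\cap\bar\Lambda\to0 .
$$
Thus $o_a$ is the sum of the orders of $\det\beta'$ and $\det\beta''$, with
respect to the lattices induced by $u^{-a}(F\cap\Lambda)$ and by $\bar\Lambda$.
As $\beta'$ is linear, the factor $u^{-a}$ may be dropped. Both orders are
nonnegative, because $\partial$ preserves $F\cap\Lambda$ and $\bar\Lambda$.
Hence $o+\nabla J_\infty=o_a\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:mod}}

Fix $\lambda$, and set
$$
\chi_a(S)=f(S)-\lambda\dim S-\phi_\cE(\lambda)+J_a(S).
$$
By \eqref{eq:fprime}, we have to bound $\chi_1$. By \eqref{eq:const},
$\chi_a(S)\leq0$ whenever $S$ is $\partial$-stable, in particular for $S=0$ and
$S=\mathbf E$.

We claim that, if $S$ is not $\partial$-stable and $a+n\leq r$, then
\begin{equation}\label{eq:sub}
\chi_{a+n}(S^+)+\chi_{a+n}(S^-)\geq2\chi_a(S).
\end{equation}
The difference of the two sides is
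$$
\nabla f+\nabla J_a+(J_{a+n}-J_a)(S^+)+(J_{a+n}-J_a)(S^-).
$$
The last two terms are nonnegative. By Lemma~\ref{lem:wron},
$\nabla f+\nabla J_a\geq(r-a)\delta-n$. We distinguish three cases.
\begin{itemize}
\item If $\delta\geq1$, then $(r-a)\delta\geq n$.
\item If $S^+$ or $S^-$ has a contact order at least $a+n$, then one of the last
two terms is at least $n$.
\item Otherwise $\delta=0$ and $J_{a+n}(S^\pm)=J_\infty(S^\pm)$. The difference
is then at least $\nabla f+\nabla J_\infty$, which is nonnegative by the first
and third assertions of Lemma~\ref{lem:wron}.
\end{itemize}
This proves the claim.

Set $h(S)=\dim S\,(n-\dim S)\leq n^2/4$. Let $\epsilon_a\geq0$ be the least
number such that $\chi_a\leq\epsilon_ah$ on all subspaces. For $0\neq S\neq
\mathbf E$ we have $\chi_a(S)\leq J_a(S)\leq a\,h(S)$, so $\epsilon_a\leq a$.
Moreover
$$
\tfrac12\big(h(S^+)+h(S^-)\big)=h(S)-c^2\leq(1-4/n^2)\,h(S).
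$$
So \eqref{eq:sub} gives $\epsilon_a\leq(1-4/n^2)\epsilon_{a+n}$ for $a+n\leq r$.
After $\ell$ steps, $\epsilon_1\leq(1+n\ell)\exp(-4\ell/n^2)$. The theorem
follows.\hfill$\square$

\section{The scaling algorithm}\label{sec:scal}

Let $F_1,\dots,F_m$ be subspaces of $k^n$, where $k$ is any field and $n\geq2$.
Let $w_i<2^L$ be positive integers and let $\mu$ be an integer. Write
$w(Z)=\sum_iw_i\dim(Z\cap F_i)$. We look for the smallest subspace $Z_0$ of
$\bar k^n$ which maximizes $f_0(Z)=w(Z)-\mu\dim Z$.

\subsection{Description}

For a positive integer $Q$ set
$$
R=1+n^3Q,\qquad C=mnR+1,\qquad q=2^{Q-L}.
$$
Take the least $Q$ such that $q\geq8nC$. Then $Q=O(L+\log(mn))$.

The algorithm maintains a weighted bundle. Its underlying bundle is
$\bigoplus_l\cO(d_l\infty)$, with $d_1\geq\dots\geq d_n$ and generic fibre
$k(t)^n$. Its subspaces are the $M(t)F_i$, for a polynomial matrix $M(t)$.
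Initially $d_l=0$, $M=1$ and $r_i=2^{-L}w_i$. The following round is performed
$Q$ times.

\begin{enumerate}
\item \emph{Doubling.} Replace $M(t)$ by $M(t^2)$, and double the $d_l$ and the
$r_i$.
\item \emph{Modifications.} While some $r_i$ is at least $R$, do the following.
Take a new scalar $z$. By Gaussian elimination, find an invertible upper
triangular matrix $P$ over $k$ such that $PM(z)F_i$ is a coordinate subspace
$k^I$. Replace $M(t)$ by $PM(t)$, and multiply the rows indexed by $I$ by $t-z$.
Add $1$ to $d_l$ for $l\in I$, and subtract $1$ from $r_i$. Permute the
coordinates so that the $d_l$ are again nonincreasing.
\end{enumerate}
At the end, take one more scalar $z$ and return
$$
M(z)^{-1}k^I,\qquad I=\{l\;:\;d_l>q\mu+4C\}.
$$
The algorithm aborts if one of the matrices $M(z)$ is singular.

The matrix $P$ is an automorphism of $\bigoplus_l\cO(d_l\infty)$. So step 2 is
indeed the modification along $M(t)F_i$ at $z$. Each round contains at most $mR$
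modifications, and ends with $r_i<R$ for all $i$.

The matrix $M(t)$ has exponential degree and is never expanded. It is stored as
a product of at most $QmR$ factors $A(t^{2^a})$, with $A$ of degree at most one
and $a\leq Q$. It is evaluated by repeated squaring. Hence the algorithm uses
polynomially many, in $n$, $m$ and $L$, field operations and tests for zero.

\subsection{Correctness}

\begin{prop}\label{prop:scal}
\begin{enumerate}
\item Over any field and for any choice of the scalars, if the algorithm returns
$0$ then $\max f_0=0$.
\item Assume that the $F_i$ are defined over a subfield of $\CC$, over which the
scalars $z$ are algebraically independent. Then the algorithm returns $Z_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ and $M$ be the final bundle and matrix. For $Z\subset\bar k^n$, follow
the subspace $M(t)Z$ during the run. Its value under $f$ starts at $2^{-L}w(Z)$.
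It is doubled in step 1, and by \eqref{eq:fprime} it does not decrease in
step~2. Since the final $r_i$ are less than $R$,
\begin{equation}\label{eq:low}
\deg_E(MZ)\geq q\,w(Z)-mnR .
\end{equation}
If the output is $0$, then $\deg_E(MZ)\leq(q\mu+4C)\dim Z$. So
$f_0(Z)\leq(4n+1)C/q<1$. As $f_0(Z)$ is an integer, the first assertion follows.

\medskip
Under the second hypothesis the algorithm does not abort. Set
$$
\phi_0(\lambda)=\max_Z\big(w(Z)-\lambda\dim Z\big),\qquad
\psi(\lambda)=\sum_l\max(d_l-q\lambda,0).
$$
A subbundle of the trivial bundle has nonpositive degree, and its general fibre
meets the $F_i$ in the generic dimensions. So the initial weighted bundle
satisfies $\phi(2^{-L}\lambda)=2^{-L}\phi_0(\lambda)$.

Apply \eqref{eq:double} and Theorem~\ref{th:mod} with $\ell=n^2Q$. The errors,
multiplied by the doublings that follow them, add up to at most
$$
2^Q\cdot mR\cdot n^2R\exp(-4Q)\leq C^2\,2^{-4Q}\leq1 .
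$$
Since $f\geq\deg_E$ for the final weighted bundle, we obtain
$\psi(\lambda)\leq q\phi_0(\lambda)+1$ for every $\lambda$.

Let $p=\dim Z_0$. By integrality, $Z_0$ maximizes $w-\lambda\dim$ for all
$\lambda\in[\mu,\mu+1/n]$. For these $\lambda$, inequality \eqref{eq:low} gives
\begin{equation}\label{eq:near}
\sum_{l\leq p}(d_l-q\lambda)\;\geq\;\deg_E(MZ_0)-pq\lambda\;\geq\;
\psi(\lambda)-C .
\end{equation}
With $\lambda=\mu$ we get $d_{p+1}\leq q\mu+C$, if $p<n$. With
$\lambda=\mu+1/n$ we get $d_p\geq q\mu+7C$, if $p>0$. Hence $I=\{1,\dots,p\}$,
and we may assume that $0<p<n$.

A rank $p$ subbundle other than the sum of the first $p$ summands has a nonzero
Pl\"ucker coordinate besides the first one. Its degree is therefore at most
$\sum_{l\leq p}d_l-6C$. But \eqref{eq:near} gives
$\deg_E(MZ_0)\geq\sum_{l\leq p}d_l-C$. So $M(t)Z_0$ is the span of the first $p$
coordinate vectors, and the output is $Z_0$.
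\end{proof}

\section{Proof of Theorem~\ref{th:zpp}}\label{sec:zpp}

\subsection{One trial}

Let $k$ be a field of characteristic $0$ or greater than $s$. Choose $y$ and the
scalars $z$ in $k$. Apply the scaling algorithm to the configuration of
Proposition~\ref{prop:lin}. If it returns $0$, answer \emph{yes}.

Otherwise let $A$ be the first projection of the output, and let
$\cS\subset\cO^N$ be the subbundle with generic fibre $k(t)A$. Check that:
\begin{enumerate}
\item[(a)] $\cS$ is isotropic, and so defines $\sigma:\PP^1\to X$;
\item[(b)] the inequality \eqref{eq:iso} given by the type of $\sigma$ fails;
\item[(c)] the evaluation map
${\rm H}^0(\sigma^*TX)\to\bigoplus_jT_{\sigma(x_j)}X/T_j$ is onto, where $T_j$
is the tangent space of the $g_jBg_j^{-1}$-orbit of $\sigma(x_j)$.
\end{enumerate}
If all three hold, answer \emph{no} and return this inequality. In all other
cases the trial gives no answer.

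The bundles $\cS$ and $\cO^N/\cS$ have polynomially bounded degree, and they can
be split by linear algebra. The space ${\rm H}^0(\sigma^*TX)$ is cut out in
$\Hom(\cS,\cO^N/\cS)$ by the linearized isotropy equations. So a trial uses
polynomially many field operations and tests for zero.

\subsection{The answers are correct}

Suppose that the answer is \emph{yes}. By Proposition~\ref{prop:scal},
$\max f_0=0$ at the chosen point of ${\rm Spec}\,\ZZ[\frac12][y]$. By
\eqref{eq:usc} this also holds at the generic point. Propositions~\ref{prop:lin}
and \ref{prop:phi} show that $(\tau_j)\in\Delta_s(K)$.

Suppose that the answer is \emph{no}. Let $\cI$ be the scheme, over
$\ZZ[1/s!]$, of pairs $(\sigma',y')$ of the same type as $(\sigma,y)$. Since $TX$
is globally generated, the scheme of morphisms $\PP^1\to X$ is smooth. Over it,
$\cI$ is open in a fibre bundle whose fibres are products of orbits of parabolic
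subgroups in $G/B$. Hence $\cI$ is smooth.

Condition (c) says that the differential of $(\sigma',y')\mapsto y'$ is onto at
$(\sigma,y)$. This projection is then smooth at that point, and its image
contains a nonempty open subset of ${\rm Spec}\,\ZZ[1/s!][y]$. So the type is
general. By Theorem~\ref{th:TW} the returned inequality holds on $\Delta_s(K)$,
and by (b) it fails at $(\tau_j)$.

\subsection{An answer is likely}

Take first $k=\CC$, with all coordinates of $y$ and all scalars $z$
algebraically independent. By Propositions~\ref{prop:scal} and \ref{prop:lin},
either the answer is \emph{yes}, or $\Phi(y)>0$ and $\cS$ is defined by $S(y)$.
In the second case (a) and (b) hold by Proposition~\ref{prop:phi} and
Lemma~\ref{lem:pd}. Condition (c) holds by generic smoothness, since $\cI$ is
smooth and defined over $\QQ$. So this generic trial gives an answer.

We simulate it in the usual way \cite{Sc}. Keeping numerators and denominators
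apart, each element tested during the generic trial is a quotient of integer
polynomials in $y$ and the $z$. These polynomials are computed by one circuit
without divisions, whose size has an explicit polynomial bound $\Theta$. Their
degrees are at most $2^\Theta$, and the absolute values of their coefficients
add up to at most $2^{2^\Theta}$.

Substitute random integers of $4\Theta$ bits for the variables. With probability
at least $3/4$, none of the nonzero polynomials among them vanishes. Each
nonzero value has $2^{O(\Theta)}$ prime factors. With probability at least
$3/4$, a random prime $p>s$, whose length is a suitable constant times $\Theta$,
divides none of these values.

In that event the trial over $\FF_p$ takes the same branches as the generic
trial, and it gives an answer. Primality can be tested deterministically
\cite{AKS}, so no error is introduced. We repeat the trial until an answer is
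obtained.\hfill$\square$

\section{A deterministic search for general flags}\label{sec:det}

\subsection{Local minima of the instability}

In this subsection $k=\CC$, and each $\tau_j$ lies in the \emph{interior} of
$\cA$. Set $\vartheta=\max_j\theta(\tau_j)<1$. Degrees of curves in $X$ are taken
in the Pl\"ucker embedding.

\begin{lemma}\label{lem:curve}
If $q,q'\in X$ lie on a connected curve of degree $a$, then
$|\wt_j(q)-\wt_j(q')|\leq a\vartheta$.
\end{lemma}

\begin{proof}
Degenerate the curve by a regular dominant one-parameter subgroup. This replaces
$q$ and $q'$ by the $T$-fixed points of their cells. By Borel's fixed point
theorem in the Chow variety, we may further assume that the curve is $T$-stable.

Let $\varpi$ be the highest weight of the Pl\"ucker representation. An
irreducible $T$-stable curve joins two fixed points of weights $v\varpi$ and
$s_\alpha v\varpi$, and has degree $|\langle v\varpi,\alpha^\vee\rangle|$. The
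values of $\wt_j$ at these points differ by
$\langle v\varpi,\alpha^\vee\rangle\,\alpha(\tau_j)$. We add up along a chain of
such curves.
\end{proof}

By \eqref{eq:usc}, the generic value of $\Phi$ is its minimum.

\begin{prop}\label{prop:local}
Assume that $\Phi(y)$ cannot be decreased by changing a single coordinate of
$y$. Then $\Phi(y)$ is the generic value of $\Phi$.
\end{prop}

\begin{proof}
We may assume that $\Phi(y)>0$. Let $\sigma$ be the morphism defined by $S(y)$.
Let $y(\lambda)$ be a coordinate line with $y(0)=y$. By the assumption and
\eqref{eq:usc}, $\Phi$ takes the value $\Phi(y)$ at the generic point of this
line. The maximizer there is unique, so it is defined over $\CC(\lambda,t)$. It
gives a rational map $\Sigma$ from $\PP^1\times\CC$ to some $X$, of degree $d$
on the general fibre.

Resolve the indeterminacies of $\Sigma$ over $\lambda=0$ by blowing up points.
The special fibre consists of a morphism $\sigma_0:\PP^1\to X$ of degree $d_0$,
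and of trees of total degree $d-d_0$. Let $a_j$ be the degree of the tree over
$x_j$, with $a_j=0$ if there is none. Set
$$
q_j=\lim_{\lambda\to0}g_j(\lambda)^{-1}\Sigma(x_j,\lambda).
$$
The point $q_j$ lies in the closure of the cell which contains
$g_j(\lambda)^{-1}\Sigma(x_j,\lambda)$ for general $\lambda$. Hence $\wt_j(q_j)$
is at least the weight of that cell. As $\tau_j$ is regular, equality holds only
if $q_j$ lies in the cell. By Lemma~\ref{lem:curve},
$$
\wt_j\big(g_j^{-1}\sigma_0(x_j)\big)\geq\wt_j(q_j)-a_j\vartheta .
$$
By Lemma~\ref{lem:pd}, the subspace $S_0$ defined by $\sigma_0$ satisfies
$$
\pd(S_0)-\eta\dim S_0\geq\Phi(y)+(d-d_0)(1-\vartheta).
$$
So equality holds everywhere. It follows that $\sigma_0=\sigma$ and $d=d_0$. The
trees are contracted, so $\Sigma$ is a morphism near $\lambda=0$, and its type is
constant there.

Consider again the smooth variety $\cI$ of pairs of the same type as
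$(\sigma,y)$. We have lifted every coordinate line through $y$ to a curve in
$\cI$ through $(\sigma,y)$. The projection from $\cI$ to the space of $y$ is thus
a submersion at this point. Hence the type of $\sigma$ is general, and the
generic value of $\Phi$ is at least $\Phi(y)$.
\end{proof}

\subsection{Evaluating the instability}

Let $\mathcal B\subset\Hom(U,U')$ be a linear space of matrices, with $U$ and
$U'$ of dimension at most $n'$. Its noncommutative rank ${\rm ncrk}\,\mathcal B$
satisfies
$$
\dim U-{\rm ncrk}\,\mathcal B=\max_{Y\subset U}\big(\dim Y-\dim\mathcal BY\big).
$$
We use two results of Ivanyos-Qiao-Subrahmanyam \cite{IQS}. Over $\QQ$, this rank
is computable in deterministic polynomial time. For $d=n'+1$, the maximal rank
of an element of $\mathcal B\otimes{\rm M}_d$ is $d\cdot{\rm ncrk}\,\mathcal B$.

With the notation of Proposition~\ref{prop:lin}, let $c=\sum_iw_i-\mu$ and
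$$
\mathcal B=\bigoplus_i\Hom(\CC^c,\CC^{w_i})\otimes\pi_i ,
\qquad U=\CC^c\otimes W .
$$
For $Y\subset U$, let $Z\subset W$ be minimal such that
$Y\subset\CC^c\otimes Z$. Then $\mathcal BY=\bigoplus_i\CC^{w_i}\otimes\pi_iZ$.
Therefore
$$
\dim U-{\rm ncrk}\,\mathcal B
=\max_Z\Big(c\dim Z-\sum_iw_i\dim\pi_iZ\Big)=\max f_0=2\Phi(y)/\eta .
$$
The size $n'$ is polynomial in $s,N,D$. So, at an integer point, $\Phi(y)$ is
computable in time polynomial in $s,N,D$ and the length of $y$.

Along a coordinate line, the generic rank of $\mathcal B\otimes{\rm M}_d$ is
witnessed by a minor of degree at most $B_0=2n'(n'+1)$ in the parameter. Thus
$\Phi$ attains its minimum on the line at one of the values $0,1,\dots,B_0$ of
the coordinate.

\subsection{Proof of Theorem~\ref{th:det}}

Assume first that the $\tau_j$ lie in the interior of $\cA$. Start with $y=0$.
As long as $\Phi$ can be decreased by giving one coordinate a value in
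$\{0,\dots,B_0\}$, do so. Since $\Phi\in\eta\ZZ\cap[0,sN]$, there are at most
$sN/\eta$ moves. By Proposition~\ref{prop:local}, the search ends at the generic
value of $\Phi$.

In general, let $\tau_0$ be the interior point of $\cA$ at which every simple
root takes the value $1/h$, where $h$ is the Coxeter number. Set
$$
\xi=\frac1{8sND},\qquad\tau'_j=(1-\xi)\tau_j+\xi\tau_0 .
$$
Choose a polynomially bounded common denominator $D'\geq8D$ for the
$\tau'_{jl}$, and compute the generic instability $\Phi'$ for $(\tau'_j)$.

Passing from $\tau$ to $\tau'$ changes the left side of \eqref{eq:iso} by at most
$2\xi sN=1/(4D)$. For $\tau$ and generic $y$, the maximum of $\pd$ is $0$ if
$(\tau_j)\in\Delta_s(K)$, and at least $1/D$ otherwise. Hence $\Phi'\leq1/(4D)$
in the first case, and $\Phi'\geq3/(4D)-1/D'>1/(2D)$ in the second. Comparing
$\Phi'$ with $1/(2D)$ decides the question.\hfill$\square$

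\end{document}
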